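\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\CH}{C\!H}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Algebraising infinitesimal deformations of cycles\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
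Morrow characterised the cycles on a fibre of a smooth, projective family in
characteristic $p$ which deform to every infinitesimal order. We study, in all
codimensions and over $\overline{\mathbb F}_p$, whether such cycles deform
algebraically. We prove that this algebraisation problem, taken modulo numerical
equivalence, is equivalent to his crystalline Variational Tate Conjecture, even
though the latter imposes a global hypothesis on the cycle. The key step is a
substitute for analytic continuation. We also solve the problem unconditionally
for a class of families which includes all fibre powers of families of curves
with full monodromy.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction and statement of main results}
Let $k=\overline{\mathbb F}_p$. By a {\em family} we mean a smooth, projective
morphism $f:X\to S$, of pure relative dimension $d$, to a smooth, connected,
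quasi-projective $k$-variety. Given $s\in S(k)$, we write $\widehat X$ for the
base change of $X$ to $\widehat\cO_{S,s}$, and $X_{s,r}$ for the $r$-th
infinitesimal neighbourhood of the fibre $X_s$. Cycles and cohomology are always
taken with rational coefficients.

A cycle $z\in\CH^i(X_s)_\Q$ can be unobstructed in a global sense or in an
infinitesimal sense:
\begin{description}
\item[(crys)] The class $cl(z)$ lifts to $H^{2i}_\crys(X)^{\phi=p^i}$.
\item[(inf)] The element of $K_0(X_s)_\Q$ with Chern character $z$ lifts to
$(\varprojlim_rK_0(X_{s,r}))_\Q$.
\end{description}
M.~Morrow proved that (inf) holds if and only if $cl(z)$ lifts to
$H^{2i}_\crys(\widehat X)^{\phi=p^i}$ \cite[Thm.~0.6]{Mo}. In particular, (crys)
implies (inf). Each condition leads to a conjecture. The first is
\cite[Conj.~0.1]{Mo}, for projective morphisms over $k$.

\begin{conjecture}[Crystalline Variational Tate Conjecture]\label{VTC}
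If $z$ satisfies (crys), then $cl(z)=cl(\tilde z)|_{X_s}$ for some
$\tilde z\in\CH^i(X)_\Q$.
\end{conjecture}

\begin{conjecture}[Algebraisation]\label{ALG}
If $z$ satisfies (inf), then some element of $K_0(\widehat X)_\Q$ has Chern
character on $X_s$ numerically equivalent to $z$.
\end{conjecture}

Both hold for divisors. In that case Conjecture \ref{ALG} follows from
Grothendieck's existence theorem, and Morrow uses this to prove Conjecture
\ref{VTC}. The same strategy, deforming infinitesimally and then algebraising,
underlies the work of S.~Bloch, H.~Esnault, and M.~Kerz in mixed characteristic
\cite{BEK}.

In higher codimension it is not clear that the algebraisation step should even
be expected to hold. Over $\mathbb C$, a class which stays Hodge near $s$ has
finite monodromy orbit, by analytic continuation, the integral structure, and
the polarisation. None of these tools is available in characteristic $p$, and
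the analogous assertion for $\Q_p$-linear combinations of cycles is false
(Remark \ref{Qp}). Our main theorem shows that Conjecture \ref{ALG} is
nevertheless no stronger than Conjecture \ref{VTC}.

\begin{theorem}[See \S\ref{sec_equiv}]\label{main}
The following are equivalent:
\begin{enumerate}
\item[(i)] Conjecture \ref{VTC} holds for all families.
\item[(ii)] Conjecture \ref{ALG} holds for all families.
\item[(iii)] The Lefschetz standard conjecture holds for all smooth, projective
$k$-varieties.
\end{enumerate}
If they hold, then every family admits a finite \'etale cover $S'\to S$,
depending only on $f$, such that each cycle satisfying (inf) is numerically
equivalent to the restriction of a cycle on $X\times_SS'$.
\end{theorem}

The passage from the formal neighbourhood of $s$ to the whole of $S$ rests on
the following unconditional result.

\begin{theorem}[See Thm.~\ref{continuation}]\label{intro_cont}
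If $c\in H^{2i}_\crys(X_s)$ lifts to $H^{2i}_\crys(\widehat X)^{\phi=p^i}$, then
$c$ lies in the fibre of an overconvergent sub-$F$-isocrystal of
$R^{2i}f_{\crys*}\cO$ whose slopes are $\ge i$ at every point of $S$.
\end{theorem}

The proof of Theorem \ref{main} needs the Lefschetz standard conjecture only to
construct one projector. When this projector is known to exist, we obtain
algebraisation in every codimension.

\begin{corollary}[See Corol.~\ref{unconditional}]\label{intro_cor}
Let $Y\to S$ be a family of connected curves, or of odd-dimensional complete
intersections in projective space, whose $\ell$-adic monodromy on the middle
cohomology is Zariski dense in the symplectic group. Let $X$ be a fibre power of
$Y$ over $S$. If $z\in\CH^i(X_s)_\Q$ satisfies (inf), then
$cl(z)=cl(\tilde z)|_{X_s}$ for some $\tilde z\in\CH^i(X)_\Q$.
\end{corollary}

These results fall short of a proof of Conjecture \ref{VTC}: we do not establish
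any of (i)--(iii) in general. Nor do we treat schemes over $k[[t]]$ which are
not completions of algebraic families (Remark \ref{arcs}). The preprint
\cite{Su} claims the Tate and Beilinson conjectures in characteristic $p$, which
would imply (iii). We have not been able to verify its Proposition 3.12, and we
do not use it.

We finish by describing the proofs and their sources. A formally horizontal
class spans a unit-root subobject at the generic point of $S$. The minimal slope
theorem of N.~Tsuzuki and M.~D'Addezio \cite{Ts,DA} controls the overconvergent
object which this generates, and Theorem \ref{intro_cont} follows. Related
comparisons of local and global $p$-adic monodromy are used on Shimura varieties
in \cite{DvH,JS}.

Theorem \ref{intro_cont} sees only one $p$-adic place of $\Qb$. To reach the
others, we separate the irreducible constituents of $R^{2i}f_*$ by an algebraic
correspondence, and let $\operatorname{Gal}(\Qb/\Q)$ act on intersection
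numbers. This is where the rationality of $z$ is used. Kronecker's theorem then
gives finite monodromy, as in \cite{Ko}.

The implication (iii)$\Rightarrow$(i) is a form of Y.~Andr\'e's deformation
principle \cite{An1,An2}; we prove the version we need. The deduction of (iii)
from (i) or (ii) combines polynomials in Frobenius \cite{KM} with C.~Voisin's
method of spreading cycles over a linear system \cite{Vo}.

\section{Preliminaries on Conjectures \ref{VTC} and \ref{ALG}}
Fix a prime $\ell\ne p$ and an isomorphism $\Qb_p\cong\Qb_\ell$, and regard
$\Qb$ as a subfield of both. We write $H^*_\ell$ for $\ell$-adic cohomology,
often omitting Tate twists.

The {\em Lefschetz standard conjecture} for a smooth, projective variety $Z$ of
dimension $n$, with ample class $L$, says that the inverse of each isomorphism
$L^j:H_\ell^{n-j}(Z)\to H_\ell^{n+j}(Z)$ is induced by an algebraic
correspondence. It does not depend on $L$. It implies that the operator
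$\Lambda_L$ completing $L$ and the grading to an $\mathfrak{sl}_2$-triple is
algebraic \cite{Kl}.

The {\em monodromy group} of a family is the Zariski closure of the image of
$\pi_1(S,s)$ in $GL(H^*_\ell(X_s))$. It is reductive \cite[\S3.4]{De}.

Every family has a model $f_0:X_0\to S_0$ over a finite field $k_0$. Having
fixed $i$, we set
\[\cH_\ell:=R^{2i}f_{0*}\Qb_\ell(i),\qquad \cH:=R^{2i}f_{0,\crys*}\cO(i).\]
The latter is an $F$-isocrystal on $S_0$ for the absolute Frobenius, and the
twist lowers its slopes by $i$. We will use the following known results.

\begin{description}
\item[(A)] The convergent $F$-isocrystal $\cH$ is overconvergent \cite{Am}. The
functor from overconvergent to convergent $F$-isocrystals is fully faithful
\cite{Ke1}. An overconvergent subobject defined over a dense open extends to
$S_0$ \cite[Prop.~5.3.1]{Ke2}.

\item[(B)] The smallest slope of an $F$-isocrystal does not decrease under
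specialisation. Over a dense open $U$ the Newton polygon is constant and there
is a slope filtration \cite{Ka}. Restriction of convergent $F$-isocrystals from
$U$ to its generic point is fully faithful \cite[Thm.~2.5.1]{DK}.

\item[(C)] (Minimal slope theorem \cite{Ts}, \cite[Thm.~4.1.3]{DA}.) Let
$\cN\ne0$ be a convergent subobject of an overconvergent $F$-isocrystal with
constant Newton polygon. Then the smallest overconvergent subobject containing
$\cN$ has the same smallest slope as $\cN$.

\item[(D)] For each irreducible overconvergent subquotient of
$\cH\otimes_{\Q_p}\Qb_p$, there is an irreducible lisse $\Qb_\ell$-sheaf with
the same Frobenius polynomials at all closed points \cite{AE,Ke3}.

\item[(E)] On a smooth, projective $k$-variety, the K\"unneth projectors are
algebraic, and the same cycles serve in $\ell$-adic and crystalline cohomology.
The characteristic polynomial of a degree zero correspondence on $H^j$ lies in
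$\Q[T]$, is the same in both theories, and depends only on the numerical class
of the correspondence \cite{KM}.
\end{description}

\begin{remark}[Rational coefficients]\label{Qp}
Let $E\to S$ be a non-isotrivial family of elliptic curves with $E_s$ ordinary.
The projector of $E_s[p^\infty]$ onto its multiplicative part lifts over
$\widehat\cO_{S,s}$ to a homomorphism $E_s[p^\infty]\to E[p^\infty]$. It defines
a $\Q_p$-linear combination of divisor classes on $E_s\times E_s$ which is
formally horizontal in the family $E_s\times E$, but does not algebraise. See
also \cite{LP}. So no purely $p$-adic argument can prove Conjecture \ref{ALG}.
\end{remark}

\begin{remark}[Other formal families]\label{arcs}
One can state Conjecture \ref{ALG} for any smooth, projective scheme over
$k[[t]]$. Such a scheme is the pullback of a family along a formal arc, which
may be Zariski dense in a base of dimension $>1$. To treat it by our method one
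would need to know that the locus where $cl(z)$ stays horizontal is algebraic.
This would be an analogue of \cite{CDK}, and we do not prove it.
\end{remark}

\section{Analytic continuation of formally horizontal classes}
The aim of this section is to prove Theorem \ref{intro_cont}, in the following
form.

\begin{theorem}\label{continuation}
Suppose that $c\in H^{2i}_\crys(X_s)$ lifts to
$H^{2i}_\crys(\widehat X)^{\phi=p^i}$. Then there is an overconvergent
sub-$F$-isocrystal $\cG\subseteq\cH$ on $S_0$, with slopes $\ge0$ at every
point, whose fibre at $s$ contains $c$.
\end{theorem}
\begin{proof}
We may assume $c\neq0$. Choose an affine neighbourhood of the image of $s$ in
$S_0$, with \'etale coordinates $t_1,\dots,t_m$. Let $R$ be the corresponding
$p$-adically complete lift of its coordinate ring to $W(k_0)$, with Frobenius
lift $\sigma(t_j)=t_j^p$. Set
\[A:=W(k)[[t_1-[t_1(s)],\dots,t_m-[t_m(s)]]].\]
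This is a flat $R$-algebra which lifts $\widehat\cO_{S,s}$, and $\sigma$ extends
to it. The value of $\cH$ on $R$ is a finite projective $R[\frac1p]$-module $M$
with a Frobenius $\varphi$ and a connection $\nabla$. By crystalline base
change, our hypothesis provides
\[\tilde c\in M\otimes_RA,\qquad\varphi(\tilde c)=\tilde c,\qquad\nabla\tilde c=0,\]
specialising to $c$ at $s$.

{\em Step 1: descent to a separable algebraic extension.}
Put $K:=k_0(S_0)$ and $L:=\Frac\widehat\cO_{S,s}$, and choose algebraic closures
$\overline K\subseteq\overline L$. The $p$-adic completions $C_K\subseteq C_L$
of $R_{(p)}\subseteq A_{(p)}$ are Cohen rings of $K$ and $L$. The lift $\sigma$
determines a Frobenius-equivariant embedding $C_L\to W(\overline L)$, which
carries $C_K$ into $W(\overline K)$.

The $t_j$ form a $p$-basis of both $K$ and $L$, so $L/K$ is separable. Hence
$K':=L\cap\overline K$ is separable algebraic over $K$. Let
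$C_{K'}\subseteq C_L$ be the corresponding completed unramified extension of
$C_K$. We claim that
\begin{equation}\label{intersection}
C_L\cap W(\overline K)=C_{K'}.
\end{equation}
Indeed, an element of the left side reduces modulo $p$ to an element of $K'$.
After subtracting an element of $C_{K'}$ we may divide by $p$, and the result
again lies in the left side. Iterating proves the claim.

By the Dieudonn\'e--Manin theorem, the Frobenius invariants of an $F$-isocrystal
over $\overline K$ do not change on extending scalars to $\overline L$. So the
coordinates of $\tilde c$, in a basis of $M_K:=M\otimes_RC_K$, lie in
$W(\overline K)[\frac1p]$. They also lie in $C_L[\frac1p]$. Hence
$\tilde c\in M\otimes_RC_{K'}$, by (\ref{intersection}). It is horizontal there,
since the derivations $\partial/\partial t_j$ extend uniquely to $C_{K'}$.

{\em Step 2: a unit-root subobject.}
The $\Q_p$-vector space
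\[V:=(M\otimes_RC_{K^{\rm sep}})^{\varphi=1,\,\nabla=0}\]
contains $\tilde c$. The Frobenius invariants of the field
$C_{K^{\rm sep}}[\frac1p]$ are $\Q_p$, so the natural map
$V\otimes_{\mathbb Z_p}C_{K^{\rm sep}}\to M\otimes_RC_{K^{\rm sep}}$ is
injective. Thus $V$ is a finite-dimensional continuous representation of
$\operatorname{Gal}(K^{\rm sep}/K)$. By Galois descent it defines a unit-root
sub-$F$-isocrystal $N\subseteq M_K$, and $\tilde c\in N\otimes_{C_K}C_L$.

Let $U\subseteq S_0$ be a dense open over which $\cH$ has constant Newton
polygon. Then $N$ injects into the generic fibre of the slope zero graded piece
of $\cH|_U$. So $V$ is a representation of $\pi_1(U)$, and $N$ extends to a
unit-root convergent $F$-isocrystal $\cN$ on $U$. By (B), the inclusion
$N\subseteq M_K$ extends to an inclusion $\cN\subseteq\cH|_U$.

{\em Step 3: the overconvergent hull.}
By (C), the smallest overconvergent subobject of $\cH|_U$ containing $\cN$ has
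slopes $\ge0$. By (A) it extends to a subobject $\cG\subseteq\cH$, and by (B)
the slopes of $\cG$ are $\ge0$ everywhere. The value of $\cH/\cG$ on $A$ is a
projective $A[\frac1p]$-module. The image of $\tilde c$ in it vanishes after
extending scalars to $C_L$, and therefore vanishes. Specialising at $s$
completes the proof.
\end{proof}

\section{The projector onto the fixed part}
Since the monodromy group is reductive, there is a unique equivariant projector
$\Pi$ from $H^*_\ell(X_s)$ onto the subspace $I$ of monodromy invariants. Its
kernel is $I^\perp$. We say that the family has {\em algebraic fixed part} if,
for every $s\in S(k)$, there is a correspondence
$\Sigma_s\in\CH^d(X_s\times X)_\Q$ whose restriction $\Pi_s$ to $X_s\times X_s$
acts on $H_\ell^*(X_s)$ as $\Pi$.

\begin{proposition}\label{fixed}
If the Lefschetz standard conjecture holds over $k$, then every family has
algebraic fixed part.
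\end{proposition}
\begin{proof}
We may assume that $X$ is connected. Let $m=\dim S$, and let $\overline S$ be a
projective closure of $S$. By \cite{dJ} there are a smooth, projective variety
$\overline X$, a morphism $\overline f:\overline X\to\overline S$, and an
alteration $g:\overline f^{-1}(S)\to X$ over $S$. Restriction followed by $g_*$
is an algebraic map $\rho:H^*_\ell(\overline X)\to H^*_\ell(X)$. Let
$\rho_s:H^*_\ell(\overline X)\to H^*_\ell(X_s)$ be its composite with
restriction to $X_s$, and let $\rho_s^t$ be the transpose of $\rho_s$. Then
$\rho_s$ has image in $I$, and $\rho_s^t$ kills $I^\perp$.

It is enough to find an algebraic endomorphism $\Gamma$ of
$H_\ell^*(\overline X)$, of degree $-2m$, such that
$\theta:=\rho_s\Gamma\rho_s^t$ is invertible on $I$. For then (E) gives
$\Pi=\theta Q(\theta)$ for some $Q\in\Q[T]$, and we take
$\Sigma_s=\rho\Gamma\rho_s^tQ(\theta)$. Under the identification
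$I=H^0(S,R^*f_*\Q_\ell)$, the map $\theta|_I$ does not depend on $s$. So we may
suppose that $R\overline f_*\Q_\ell$ is lisse near $s$.

By the decomposition theorem \cite{BBD}, we may write
$R\overline f_*\Q_\ell[\dim\overline X]\cong\bigoplus_bP_b[-b]$ with each $P_b$
perverse and semisimple. Thus
\[H^*_\ell(\overline X)=\bigoplus_{a,b}H_{a,b},\qquad
H_{a,b}:=H^a(\overline S,P_b),\qquad |a|\le m.\]
Let $h$ be the pullback of an ample class on $\overline S$, and let $L$ be an
ample class on $\overline X$. Cup product with $h$ has bidegree $(2,0)$ and
satisfies Hard Lefschetz for the grading $a$. Cup product with $L$ is a sum
$\sum_{j\ge0}L_j$, where $L_j$ has bidegree $(j,2-j)$. The operator $L_0$
commutes with $h$ and satisfies Hard Lefschetz for the grading $b$.

Let $r$ be the map from $H^*_\ell(\overline X)$ to the stalk of
$R^*\overline f_*\Q_\ell$ at $s$, and let $r^t$ be the Gysin map in the opposite
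direction. The map $r$ kills $H_{a,b}$ for $a>-m$, and identifies
$\bigoplus_bH_{-m,b}$ with the monodromy invariants of the stalk. Dually, $r^t$
factors through the coinvariants and lands in $\bigoplus_bH_{m,b}$. The
composite $r^tr$ is cup product with the class of the point $s$, which is a
nonzero multiple of $h^m$. Write $h^{-m}:H_{m,b}\to H_{-m,b}$ for the inverse of
$h^m$. It follows that $rh^{-m}r^t$ is a nonzero multiple of the projector onto
the invariants of the stalk. Now $\rho_s=g_*r$ and $\rho_s^t=r^tg^*$, where the
maps $g_*,g^*$ between stalks are equivariant and $g_*g^*=\deg g$. Therefore
\begin{equation}\label{leading}
\rho_sh^{-m}\rho_s^t\ \text{ is a nonzero multiple of }\Pi.
\end{equation}

For $\tau\ne0$, let $\delta_\tau$ act on $H_{a,b}$ as $\tau^a$. Then
\[\delta_\tau(L+\tau^{-2}h)\delta_\tau^{-1}=h+L_0+\tau L_1+\tau^2L_2+\cdots.\]
At $\tau=0$ the right side satisfies Hard Lefschetz for the total degree. So the
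operator $\Lambda(\tau)$ completing it to an $\mathfrak{sl}_2$-triple is a
rational function of $\tau$, regular at $0$, and
$\Lambda(0)=\Lambda_h+\Lambda_{L_0}$. The component of $\Lambda(0)^m$ from $a=m$
to $a=-m$ is $\Lambda_h^m=(m!)^2h^{-m}$. By (\ref{leading}), the operator
\[\rho_s\,\Lambda_{L+\tau^{-2}h}^m\,\rho_s^t=\tau^{2m}\rho_s\,\Lambda(\tau)^m\rho_s^t\]
is therefore invertible on $I$ for all but finitely many $\tau$. Take $\tau=1/N$
with $N$ a large integer. Then $L+N^2h$ is ample, and
$\Gamma:=\Lambda_{L+N^2h}^m$ is algebraic by hypothesis.
\end{proof}

\section{Algebraisation}
We first construct a correspondence which separates the constituents of
$\cH_\ell$.

\begin{lemma}\label{separate}
Suppose that $X\times_SX\to S$ has algebraic fixed part. Then, after enlarging
$k_0$, there exists $u\in\CH^d(X_0\times_{S_0}X_0)_\Q$ with the following
property: in each generalised eigenspace of $u$ on $\cH_\ell$, all irreducible
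subquotients are isomorphic.
\end{lemma}
\begin{proof}
Enlarge $k_0$ so that the graded pieces $M_1,\dots,M_t$ of a Jordan--H\"older
filtration of $\cH_\ell$ are geometrically irreducible. Let $x$ be a closed
point of $S_0$, with a chosen $k$-point above it. The geometric Frobenius $F_x$
on the stalk of $\cH_\ell$ is induced by a rational multiple of the graph of the
Frobenius endomorphism of $X_x$. Apply to this cycle the correspondence
$\Sigma_x$ of the family $X\times_SX$. We obtain a cycle $u_x$ on $X\times_SX$,
which acts on the stalk at $x$ as the projection of $F_x$ to the
monodromy-invariant endomorphisms.

Projection to invariants commutes with equivariant maps. Hence $u_x$ preserves
the filtration, and by Schur's lemma it acts on $M_j$ as the scalar
$\tr(F_x|M_j)/\rk M_j$. If $M_j\not\cong M_{j'}$, then by Chebotarev's theorem
these scalars differ for some $x$. So a sufficiently general $\Q$-linear
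combination $u$ of finitely many $u_x$ acts by distinct scalars on
non-isomorphic $M_j$. Finally, enlarge $k_0$ so that $u$ is defined over it. The
$M_j$ remain irreducible.
\end{proof}

\begin{theorem}\label{algebraisation}
Let $f:X\to S$ be a family such that $X\to S$ and $X\times_SX\to S$ have
algebraic fixed part, and let $z\in\CH^i(X_s)_\Q$.
\begin{enumerate}
\item[(i)] If $z$ satisfies (crys), then $cl(z)=cl(\tilde z)|_{X_s}$ for some
$\tilde z\in\CH^i(X)_\Q$.
\item[(ii)] If the monodromy group is connected and $z$ satisfies (inf), then
$z$ is numerically equivalent to $\tilde z|_{X_s}$ for some
$\tilde z\in\CH^i(X)_\Q$.
\item[(iii)] In the situation of (ii), suppose that the irreducible subquotients
of $\cH_\ell$ are geometrically irreducible and have Frobenius polynomials in
$\Q[T]$. Then $\tilde z$ may be chosen so that $cl(z)=cl(\tilde z)|_{X_s}$.
\end{enumerate}
\end{theorem}
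\begin{proof}
Put $c=cl(z)$, and let $u$ be as in Lemma \ref{separate}. By (A), $u$ acts on
$\cH$ as an endomorphism of overconvergent $F$-isocrystals. By (E), it has the
same characteristic polynomial $\chi\in\Q[T]$ on $\cH$ and on $\cH_\ell$.

For each root $\alpha$ of $\chi$, let $e_\alpha\in\Qb[T]/(\chi)$ be the
idempotent supported at $\alpha$. Then $\gamma(e_\alpha)=e_{\gamma\alpha}$ for
$\gamma\in\operatorname{Gal}(\Qb/\Q)$. Substituting $u$ for $T$, we obtain
direct summands $e_\alpha\cH_\ell$ of $\cH_\ell$ and $e_\alpha\cH$ of
$\cH\otimes\Qb_p$. Applying (E) to the correspondences $u^aF_x^b$ shows the
following:
\begin{quote}
$(*)$ The objects $e_\alpha\cH_\ell$ and $e_\alpha\cH$ have the same Frobenius
polynomials. These lie in $\Qb[T]$, and $\gamma$ carries them to the Frobenius
polynomials of $e_{\gamma\alpha}\cH_\ell$.
\end{quote}
Let $M_\alpha$ be the irreducible subquotient of $e_\alpha\cH_\ell$, which is
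unique up to isomorphism. By $(*)$, (D), and Chebotarev's theorem, every
irreducible overconvergent subquotient of $e_\alpha\cH$ has the same Frobenius
polynomials as $M_\alpha$.

If $J$ is a Galois-stable set of roots of $\chi$, then
$e_J:=\sum_{\alpha\in J}e_\alpha$ has rational coefficients. We may therefore
regard it as a cycle on $X\times_SX$.

\medskip
{\em Claim. If $\pi_1(S)$ acts trivially on $e_J\cH_\ell$, then
$e_Jc=cl(\tilde z)|_{X_s}$ for some $\tilde z\in\CH^i(X)_\Q$.}

Indeed, the correspondence $\psi:=e_J\Pi_se_J$ then acts on $H^{2i}_\ell(X_s)$
as $e_J$. On $H^{2i}_\crys(X_s)$ it kills the image of $1-e_J$, and by (E) it is
unipotent on the image of $e_J$. So $e_J=\psi Q(\psi)$ on $H^{2i}_\crys(X_s)$
for some $Q\in\Q[T]$. The cycle
\[\tilde z:=e_J\,\Sigma_s\,e_J\,Q(\psi)\,z\]
has the required property.

\medskip
(i): The space $H^0(S,\cH)^{\varphi=1}$ is a finite-dimensional continuous
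representation of $\operatorname{Gal}(k/k_0)$. It corresponds to a unit-root
$F$-isocrystal over $k_0$, whose pullback $\cN$ to $S_0$ maps to $\cH$. This map
is overconvergent by (A). By (crys), the fibre at $s$ of its image contains $c$.

So if $e_\alpha c\ne0$, there is a nonzero map $\cN\otimes\Qb_p\to e_\alpha\cH$.
Then $M_\alpha$ has rank one, and for some constant $\beta$ each $F_x$ acts on
it as $\beta^{\deg x}$. By $(*)$, for any conjugate $\gamma\alpha$, all
eigenvalues of $F_x$ on $e_{\gamma\alpha}\cH_\ell$ equal $(\gamma\beta)^{\deg x}$.
By Chebotarev's theorem and geometric semisimplicity, $\pi_1(S)$ acts trivially
on $e_{\gamma\alpha}\cH_\ell$. Let $J$ be the set of conjugates of those
$\alpha$ with $e_\alpha c\ne0$. Then $e_Jc=c$, and the Claim applies.

\medskip
(ii): Call $\alpha$ {\em effective} if, at every closed point, the Frobenius
eigenvalues of $M_\alpha$ are integral in $\Qb_p$. By \cite[Thm.~0.6]{Mo}, the
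class $c$ satisfies the hypothesis of Theorem \ref{continuation}. Let $\cG$ be
the subobject which that theorem provides.

Suppose that $\alpha$ is not effective. Then every irreducible overconvergent
subquotient of $e_\alpha\cH$ has a negative slope at some point. So the map
$e_\alpha:\cG\otimes\Qb_p\to e_\alpha\cH$ is zero, whence
\begin{equation}\label{vanish}
e_\alpha c=0\quad\text{in }H^{2i}_\crys(X_s)^{\phi=p^i}\otimes_{\Q_p}\Qb_p.
\end{equation}
For any $w\in\CH^{d-i}(X_s)_\Q$, the algebraic number $\deg(e_\alpha z\cdot w)$
therefore vanishes. Since $u$, $z$, and $w$ have rational coefficients,
\[\deg(e_{\gamma\alpha}z\cdot w)=\gamma\big(\deg(e_\alpha z\cdot w)\big)=0\]
for all $\gamma\in\operatorname{Gal}(\Qb/\Q)$. Let $J$ be the set of roots all
of whose conjugates are effective. We have shown that $z$ is numerically
equivalent to $e_Jz$.

By $(*)$, the Frobenius polynomials of $e_J\cH_\ell$ lie in $\Q[T]$. Their
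coefficients are integral at $p$, by the definition of $J$. They are integral at
all other primes, because the Frobenius eigenvalues on $H^{2i}_\ell(X_x)$ are
algebraic integers. By the Weil conjectures, all their complex roots have
absolute value $1$. By Kronecker's theorem these roots are roots of unity, and
only finitely many polynomials occur.

By Chebotarev's theorem, every element of $\pi_1(S_0)$ has one of these
characteristic polynomials on $e_J\cH_\ell$. The same then holds for every
element of the monodromy group. This group is connected, so it acts unipotently.
It is also reductive, so it acts trivially. The Claim now applies.

\medskip
(iii): The hypothesis is preserved on enlarging $k_0$. Together with $(*)$, it
shows that every conjugate of an effective root is effective. So (\ref{vanish})
gives $e_Jc=c$.
\end{proof}

\begin{corollary}\label{unconditional}
Let $f:X\to S$ be a family with connected monodromy group. Suppose that the
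monodromy invariants of $H^*_\ell(X_s)$ and of $H^*_\ell(X_s\times X_s)$ are
spanned by classes of cycles on $X$ and on $X\times_SX$ respectively. Then
Conjecture \ref{ALG} holds for $f$. Moreover, Corollary \ref{intro_cor} is true.
\end{corollary}
\begin{proof}
Choose cycles $x_a$ on $X$ whose classes form a basis of $I$. Their intersection
matrix on a fibre is rational and invertible, so the dual basis is also
represented by cycles $y_a$ on $X$. Then $\Sigma_s:=\sum_ay_a|_{X_s}\times x_a$
shows that $X\to S$ has algebraic fixed part. The same argument applies to
$X\times_SX$. Theorem \ref{algebraisation}(ii) now proves the first assertion.

In the situation of Corollary \ref{intro_cor}, let $V$ be the middle cohomology
of $Y_s$. The monodromy group is $Sp(V)$. By the first fundamental theorem of
invariant theory, the invariants in the cohomology of any power of $Y_s$ are
generated by diagonals and pullbacks of a relatively ample class. So the
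hypotheses above hold. Furthermore, $\cH_\ell$ is a sum of Tate twists of tensor
powers of $V$. Its constituents therefore come from irreducible algebraic
representations of $GSp(V)$. They are geometrically irreducible and have
rational Frobenius polynomials, so Theorem \ref{algebraisation}(iii) applies.
\end{proof}

\section{Equivalence of the conjectures}\label{sec_equiv}
It remains to deduce the Lefschetz standard conjecture from each of the two
conjectures.

\begin{proposition}\label{converse}
Assume Conjecture \ref{VTC} or Conjecture \ref{ALG} for all families. Let $Z$ be
a smooth, projective, connected $k$-variety of even dimension $n\ge2$, with
ample class $L$. Then the inverse of $L:H_\ell^{n-1}(Z)\to H_\ell^{n+1}(Z)$ is
algebraic.
\end{proposition}
\begin{proof}
Replace $L$ by a large multiple. Let $\mathcal Y\to S$ be the family of smooth
members of $|L|$, and put $X:=\mathcal Y\times_S\mathcal Y$. For a member
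$\iota:Y\to Z$ we have
\[H_\ell^{n-1}(Y)=\iota^*H_\ell^{n-1}(Z)\oplus V,\qquad V:=\ker\iota_*\ne0.\]
Since $Y$ has odd dimension, the image of $\pi_1(S)$ is open in $Sp(V)$
\cite[Thm.~4.4.1]{De}.

{\em Step 1: a cycle satisfying (crys).}
Consider the elements of $\pi_1(S_0)$ which have no common eigenvalue on the two
summands. They form an open subset stable under conjugation. It is nonempty,
since some element of $\pi_1(S)$ has no eigenvalue $1$ on $V$. By Chebotarev's
theorem it contains the Frobenius of a closed point. Let $s\in S(k)$ lie above
this point, and let $Y$ be the corresponding member.

By (E), some $\Q$-polynomial $\pi$ in the Frobenius of $Y$ acts on $H^*(Y)$, in
both theories, as the Frobenius-equivariant projector onto $\iota^*H^{n-1}(Z)$.
In crystalline cohomology, where Hard Lefschetz holds by \cite{KM}, this
projector is $\iota^*L^{-1}\iota_*$. So $cl(\pi)$ is the restriction to
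$Y\times Y$ of the class
$L^{-1}\in H^{2n-2}_\crys(Z\times Z)^{\phi=p^{n-1}}$. Pulling back along
$X\to Z\times Z$ shows that $\pi$ satisfies (crys), and hence (inf).

{\em Step 2: extension to $X$.}
Either conjecture yields a connected \'etale neighbourhood $U$ of $s$, and a
cycle on $X\times_SU$ whose restriction $\pi'$ to $Y\times Y$ is numerically
equivalent to $\pi$. For Conjecture \ref{VTC} this is clear. For Conjecture
\ref{ALG}, use N\'eron--Popescu desingularisation to descend the class from
$\widehat\cO_{S,s}$ to a smooth algebra over the Henselisation of $\cO_{S,s}$.
Then pull back along a section through the given closed point, as in the proof
of \cite[Thm.~1.4]{Mo}.

On $H^{n-1}_\ell(Y)$, the map $\pi'$ commutes with an open subgroup of $Sp(V)$.
So it has the form $\pi_1'\oplus\lambda\,\mathrm{id}_V$, and it commutes with
all of $\pi_1(S)$. By (E) we have $\tr(\pi'^a\pi)=\tr(\pi)$ for all $a\ge1$, and
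$\tr(\pi'(1-\pi))=0$, on $H_\ell^{n-1}(Y)$. Hence $\pi'_1$ is unipotent and
$\lambda=0$.

Over a dense open of $S$, the map $U\to S$ is finite \'etale. Push our cycle
forward along it, divide by the degree, and take the closure in $X$. Since
$\pi'_1\oplus0$ is invariant under $\pi_1(S)$, the resulting cycle $\tilde\pi$
again acts on $H_\ell^{n-1}(Y)$ as $\pi'_1\oplus0$.

{\em Step 3: descent to $Z\times Z$.}
The variety $X$ is open in
\[\{(Y',y_1,y_2)\in|L|\times Z\times Z:\ y_1,y_2\in Y'\}.\]
This is a projective bundle over the diagonal of $Z\times Z$, and also over the
complement of the diagonal. The hyperplane class of $|L|$ restricts to zero on
$Y\times Y$, and the preimage of the diagonal has codimension $n-1$ in $X$. By
the localisation sequence and the projective bundle formula,
\[\tilde\pi|_{Y\times Y}=\Gamma|_{Y\times Y}+a\Delta_Y\]
for some $\Gamma\in\CH^{n-1}(Z\times Z)_\Q$ and $a\in\Q$. The first term acts as
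$\iota^*\Gamma\iota_*$, which kills $V$. So $a=0$, and $\Gamma L=\pi'_1$ on
$H_\ell^{n-1}(Z)$. As $\pi'_1$ is unipotent, $L^{-1}=Q(\Gamma L)\Gamma$ for some
$Q\in\Q[T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (iii). By Proposition \ref{fixed}, every family has algebraic fixed part.
So Theorem \ref{algebraisation}(i) gives (i). Let $S'\to S$ be a connected
finite \'etale cover over which the monodromy group is connected. Passing to
$S'$ does not change $\widehat X$. So Theorem \ref{algebraisation}(ii) gives
(ii), together with the final assertion of the theorem.

Now assume (i) or (ii). We first extend Proposition \ref{converse} to odd $n$.
Apply it to $Z\times E$, where $E$ is an elliptic curve, with a product
polarisation. The Lefschetz operator on $H_\ell^n(Z\times E)$ has
\[L\otimes1:H_\ell^{n-1}(Z)\otimes H_\ell^1(E)\longrightarrow
H_\ell^{n+1}(Z)\otimes H_\ell^1(E)\]
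as a direct summand. By (E), $L^{-1}\otimes1$ is therefore algebraic. Its
partial trace along $E$ is $-2L^{-1}$, so $L^{-1}$ is algebraic.

Finally, let $Z$ have any dimension $n$, and let $j\ge1$. Put
$W:=Z\times\mathbb P^{j-1}$, polarised by $L+h$, where $h$ is the hyperplane
class. For $x\in H_\ell^{n-j}(Z)$, the class
\[y:=\sum_{a=0}^{j-1}(-h)^aL^{j-1-a}x\in H_\ell^{\dim W-1}(W)\]
satisfies $(L+h)y=L^jx$, and its pushforward to $Z$ is $(-1)^{j-1}x$. We have
shown that the inverse of $L+h$ in this degree is algebraic. Hence so is the
inverse of $L^j:H_\ell^{n-j}(Z)\to H_\ell^{n+j}(Z)$, which proves (iii).
\end{proof}

\end{document}
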